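\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\subset}{\subseteq}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{thmA}{Theorem}
\theoremstyle{definition}
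\newtheorem{Rem}[Thm]{Remark}
\newtheorem{definition}[Thm]{Definition}
\newtheorem{example}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Tanisaki's conjecture on associated varieties]{Tanisaki's conjecture on associated varieties and the quantization of orbital varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a complex semisimple Lie algebra. In 1988 Tanisaki conjectured that the associated varieties of simple highest weight modules define a triangular bijection between Kazhdan--Lusztig right cells and the orbital varieties of special nilpotent orbits. We prove this by one argument for all types, including the open cases $F_4$, $E_7$ and $E_8$. It follows that two integral simple highest weight modules have the same associated variety exactly when they belong to the same right cell. We also show that Joseph's quantization problem has a negative answer in type $A$: some orbital variety of $\mathfrak{sl}_{12}$ is not the associated variety of any highest weight module. In every classical type, the proportion of weakly quantizable orbital varieties decays exponentially with the rank.
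\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\fg$ be a complex semisimple Lie algebra and $G$ its adjoint group. Fix a Borel subgroup $B$ with Lie algebra $\fb=\fh\oplus\fn$, and use the Killing form to regard subsets of $\fg^*$ as subsets of $\fg$. The associated variety $V(L)$ of a simple highest weight module $L$ then lies in $\fn$. Its irreducible components are \emph{orbital varieties}, that is, components of $\overline{\cO}\cap\fn$, where $\cO$ is the nilpotent orbit attached to $\Ann(L)$ \cite{Jo84,BB}. The orbit method views $L$ as a quantization of $V(L)$, and this raises two questions. How much of $L$ can be recovered from $V(L)$? Which orbital varieties have the form $V(L)$?

For the minimal orbit, both questions are answered by Joseph \cite{Jo98} and by Bai, Ma, Xiao and Xie \cite{BMXX}. The difficulty for other orbits is that $V(L)$ may be reducible even at integral infinitesimal character. This was discovered by Tanisaki in types $B$ and $C$ \cite{Ta} (see also \cite{BZ}), and by Williamson in type $A$ \cite{Wi}.

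Let $W$ be the Weyl group and $\rho$ the half sum of the positive roots. Write $L(\lambda)$ for the simple module of highest weight $\lambda-\rho$, and put $L_w=L(-w\rho)$. The variety $V(L_w)$ depends only on the right cell of $w$. Each two-sided cell corresponds to a special orbit $\cO$, and it contains as many right cells as $\cO$ has orbital varieties. Tanisaki \cite[Conjecture 3.4]{Ta} conjectured that there are a bijection $w\mapsto Y_w$ between these two sets and an ordering of the orbital varieties, such that $V(L_w)$ is the union of $Y_w$ and of some orbital varieties preceding $Y_w$.

In type $A$ this is a result of Borho and Brylinski \cite{BB}. Tanisaki verified it for $G_2$, for $E_6$, and for nine of the eleven special orbits of $F_4$. McGovern \cite{Mc} proved it in types $B$, $C$ and $D$ by means of domino tableaux. Trapa \cite{Tr} later obtained a triangularity theorem for classical groups from characteristic cycles of Harish-Chandra modules. Types $F_4$, $E_7$ and $E_8$ have remained open; see \cite[\S3.1]{BBLX}. The minimal special orbit is treated in all types in the recent paper \cite{BJW}.

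Our main result proves the conjecture. For $w\in W$, set $\cV(w)=\overline{B(\fn\cap w\fn)}$.

\begin{thmA}[Theorem \ref{main}]\label{A}
Let $\cO$ be a special nilpotent orbit and $\sC$ the corresponding two-sided cell. One can number the orbital varieties of $\cO$ as $Y_1,\dots,Y_N$, and choose representatives $w_1,\dots,w_N$ of the right cells in $\sC$, so that
\[
\cV(w_i)\subset Y_i\subset V(L_{w_i})\subset Y_1\cup\dots\cup Y_i\qquad(1\le i\le N).
\]
\end{thmA}

By \cite[\S5]{Jo84}, it follows that in every special representation of a Weyl group, the Goldie rank polynomials and the characteristic polynomials of the orbital varieties are related by a triangular matrix.

The proof has three steps. We first describe the inclusions $\cV(x)\subset V(L_w)$ in terms of characteristic cycles. This yields the theorem when $\cO$ is the smallest orbit occurring at some integral infinitesimal character, possibly singular. We then show that the conclusion is preserved by induction of nilpotent orbits. By the Bala--Carter theorem for the dual Lie algebra, every special orbit is reached in this way. Beyond standard facts on cells and special orbits, the argument uses no case analysis and none of the known cases of the conjecture.

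For an integral weight $\lambda$, let $w_\lambda$ be the shortest element of $W$ for which $w_\lambda^{-1}\lambda$ is anti-dominant. Theorem \ref{A} answers the first question above for such weights.

\begin{thmA}[Theorem \ref{cons}]\label{B}
The following statements hold in all types.
\begin{enumerate}
\item There is exactly one bijection $w\mapsto Y_w$, from the right cells of $W$ to the orbital varieties of special orbits, such that $Y_w$ is a component of $V(L_w)$.
\item For integral $\lambda$ and $\nu$, one has $V(L(\lambda))=V(L(\nu))$ if and only if $w_\lambda\sim_Rw_\nu$.
\item Every special orbit has an orbital variety of the form $V(L_w)$.
\end{enumerate}
\end{thmA}

Statement (2) was known for classical $\fg$ and for highest weight Harish-Chandra modules \cite[\S3]{BBLX}. For earlier forms of (3), see \cite{Me} and \cite[\S2]{BJW}.

We turn to the second question. Joseph \cite{Jo98} calls an orbital variety \emph{weakly quantizable} if it is the associated variety of some highest weight module, integral or not. He found varieties without this property in type $B$. For $\mathfrak{sl}_n$, Joseph and Melnikov \cite[1.1]{JM} state that every orbital variety is weakly quantizable, and they pose the finer problem of quantizing all of them strongly. Their statement rests on the irreducibility of $V(L_w)$ claimed in \cite{Me}, which Williamson disproved. His example concerns integral weights, so it leaves room for a quantization with nonintegral highest weight. We rule this out.

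\begin{thmA}[Theorem \ref{typeA}]\label{C}
Let $\fg=\mathfrak{sl}_n$. For every $\lambda\in\fh^*$, the variety $V(L(\lambda))$ is a union of varieties $V(L_w)$. The orbital variety $\cV(w)$ is weakly quantizable if and only if $V(L_w)$ is irreducible. In particular, $\mathfrak{sl}_{12}$ has an orbital variety which is not weakly quantizable.
\end{thmA}

In large rank, both failures are the rule.

\begin{thmA}[Theorem \ref{asym}]\label{D}
There is $\varepsilon>0$ such that, for every classical simple Lie algebra of sufficiently large rank $n$:
\begin{enumerate}
\item $V(L_w)$ has at least $e^{\varepsilon n}$ irreducible components for all but at most $e^{-\varepsilon n}|W|$ elements $w\in W$;
\item the proportion of orbital varieties which are weakly quantizable is at most $e^{-\varepsilon n}$.
\end{enumerate}
\end{thmA}

The paper is arranged as follows. Section 2 collects the known results that we use. Section 3 determines the orbital varieties contained in $V(L_w)$, and Section 4 proves Tanisaki's conjecture. Nonintegral weights are treated in Section 5, and classical algebras of large rank in Section 6.

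\section{Notations and preliminaries}

Let $\Phi\supset\Phi^+\supset\Delta$ be the roots, the positive roots and the simple roots, and let $\bar\fn$ be opposite to $\fn$. We write $\ell$ for the length function, $\le$ for the Bruhat order and $w_0$ for the longest element of $W$. For $\lambda\in\fh^*$, put $\Phi_{[\lambda]}=\{\alpha\in\Phi\mid\langle\lambda,\alpha^\vee\rangle\in\mathbb Z\}$.

A subset $I\subset\Delta$ determines a parabolic subgroup $P_I\supset B$ with Lie algebra $\fl_I\oplus\fu_I$. Put $\fn_I=\fn\cap\fl_I$ and $\bar\fn_I=\bar\fn\cap\fl_I$, and let $B_I$ be the intersection of $B$ with the Levi subgroup. Let $W_I$ be the Weyl group of $\fl_I$ and $w_I$ its longest element. The set
\[
W^I=\{y\in W\mid ys_\alpha>y\text{ for all }\alpha\in I\}
\]
consists of the shortest representatives of $W/W_I$. On all other objects, a superscript $I$ means that the object is formed for $\fl_I$ in place of $\fg$, as in $L^I_v$ and $\cV^I(v)$ for $v\in W_I$. The center of $\fl_I$ plays no role.

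\subsection{Orbital varieties and associated varieties}

For a nilpotent orbit $\cO$, let $A(\cO)$ be the component group of the centralizer in $G$ of one of its points. The first lemma is due to Spaltenstein and Steinberg \cite{Sp,St}; see also \cite{Jo84}.

\begin{Lem}\label{SS}
Every orbital variety of $\cO$ meets $\cO$ and has dimension $\frac12\dim\cO$. The map $w\mapsto(\cV(w),\cV(w^{-1}))$ sends $W$ onto the set of pairs of orbital varieties belonging to a common orbit. A pair belonging to $\cO$ has at most $|A(\cO)|$ preimages.
\end{Lem}

For the next lemma, see \cite[Proposition 4.7]{Jo84}, \cite[Proposition 6.11]{BB} and \cite[Lemma 5.2]{BBM}.

\begin{Lem}\label{AV}
Let $\lambda\in\fh^*$. All irreducible components of $V(L(\lambda))$ are orbital varieties of one orbit, namely the dense orbit in the associated variety of $\Ann(L(\lambda))$. If $\lambda$ is integral, then $V(L(\lambda))=V(L_{w_\lambda})$.
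\end{Lem}

We denote the orbit attached to $L_w$ by $\cO_w$. The associated variety of a highest weight module is the union of those of its composition factors. Hence a weakly quantizable orbital variety always has the form $V(L(\lambda))$.

If $\cO'$ is a nilpotent orbit of $\fl_I$, the induced orbit $\cO=\Ind_{\fl_I}^{\fg}\cO'$ of \cite{LS} satisfies
\begin{equation}\label{ind}
\overline{\cO}=G(\overline{\cO'}+\fu_I),\qquad \dim\cO=\dim\cO'+2\dim\fu_I.
\end{equation}
Applying this to the orbits in the boundary of $\cO'$, we see that
\begin{equation}\label{bdry}
G\big((\overline{\cO'}\setminus\cO')+\fu_I\big)\text{ is closed and does not meet }\cO.
\end{equation}

\subsection{Cells}

We use the preorders $\le_L$, $\le_R$ and $\le_{LR}$ of \cite{KL}, for which $w_0$ is the smallest element. Parts (1) and (2) below are in \cite[\S2]{KL}. For parts (3) and (4), see \cite[\S\S14--15]{Lu03} and \cite[12.15, 12.16]{Lu84}.

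\begin{Lem}\label{cells}
Let $x,y,z,w\in W$.
\begin{enumerate}
\item If $z=xy$ and $\ell(z)=\ell(x)+\ell(y)$, then $z\le_Ly$ and $z\le_Rx$.
\item The set $\{\alpha\in\Delta\mid ws_\alpha<w\}$ is constant on left cells. The set $\{\alpha\in\Delta\mid s_\alpha w<w\}$ is constant on right cells.
\item One has $w\sim_{LR}w^{-1}$. If $z\le_Rw$ and $z\sim_{LR}w$, then $z\sim_Rw$.
\item A left cell and a right cell in the same two-sided cell have a common element.
\end{enumerate}
\end{Lem}

The following lemma combines results of Joseph \cite{Jo80}, Barbasch--Vogan \cite{BV82,BV83} and Hotta \cite{Ho84}. It is the setting of Tanisaki's conjecture \cite[\S3]{Ta}.

\begin{Lem}\label{count}
The map $w\mapsto\cO_w$ induces a bijection from two-sided cells to special orbits. The number of right cells in a two-sided cell equals the number of orbital varieties of its orbit. Both numbers are the dimension of the corresponding special representation.
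\end{Lem}

\subsection{Characteristic cycles}

Let $\cB=G/B$ and $d=\dim\cB$. We write
\[
T^*\cB=\{(\xi,gB)\mid\xi\in g\fn\},\qquad \mu(\xi,gB)=\xi .
\]
Let $T_x$ be the closure of the conormal bundle of the Schubert cell $C_x=BxB/B$. The $T_x$ have dimension $d$ and are the irreducible components of $\mu^{-1}(\fn)$. Moreover $\mu(T_x)=\cV(x)$.

The localization $\cL_w$ of $L_w$ is the intersection cohomology $\mathcal D$-module of $\overline{C_w}$. Denote its characteristic variety by $\Ch(\cL_w)$ and its characteristic cycle by
\[
\CC(\cL_w)=\sum_{x\in W}m_{x,w}[T_x],\qquad m_{x,w}\in\mathbb Z_{\ge0}.
\]
We need the following standard properties; see \cite{BB,KT,Ta}.

\begin{Lem}\label{cc}
Let $x,z,w\in W$ and $\alpha\in\Delta$.
\begin{enumerate}
\item One has $m_{w,w}=1$ and $m_{x,w}=m_{x^{-1},w^{-1}}$. If $m_{x,w}\ne0$, then $x\le w$.
\item $V(L_w)=\mu(\Ch(\cL_w))=\bigcup_{m_{x,w}\ne0}\cV(x)$.
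\item If $m_{x,w}\neq0$ and $ws_\alpha<w$, then $xs_\alpha<x$.
\item If $z\le_Rw$, then $V(L_z)\subset V(L_w)$.
\end{enumerate}
\end{Lem}

\section{Orbital varieties inside an associated variety}

In this section we describe all orbital varieties contained in $V(L_w)$, including those of smaller orbits.

\begin{Thm}\label{sat}
For every $w\in W$,
\[
\bigcup_{z\le_Rw}\Ch(\cL_z)=\mu^{-1}(V(L_w)).
\]
Consequently, $\cV(x)\subset V(L_w)$ if and only if $m_{x,z}\ne0$ for some $z\le_Rw$.
\end{Thm}

This is an analogue for $\mathcal D$-modules of a theorem of Hinich and Joseph \cite{HJ}, who describe inclusions of orbital varieties by convolution in Borel--Moore homology. The positivity used in the proof is the one behind Hotta's formula for the Springer action \cite{Ho84,Ho85}.

For $\alpha\in\Delta$, write $P_\alpha$ and $\fu_\alpha$ for $P_{\{\alpha\}}$ and $\fu_{\{\alpha\}}$. Consider the smooth divisor
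\[
D_\alpha=\{(\xi,gB)\mid\xi\in g\fu_\alpha\}\subset T^*\cB
\]
and the $\mathbb P^1$-bundle
\[
q_\alpha:D_\alpha\to T^*(G/P_\alpha),\qquad(\xi,gB)\mapsto(\xi,gP_\alpha).
\]
We call the fibers of $q_\alpha$ the \emph{$\alpha$-lines}. The next lemma is well known \cite{Sp}.

\begin{Lem}\label{lines}
Any two points in a fiber of $\mu$ are joined by a chain of $\alpha$-lines, with varying $\alpha\in\Delta$.
\end{Lem}

\begin{proof}
Let the points be $(\xi,gB)$ and $(\xi,g'B)$. Choose a reduced expression $s_{\alpha_1}\cdots s_{\alpha_k}$ for the relative position of $gB$ and $g'B$. There is a unique sequence $gB=g_0B,\dots,g_kB=g'B$ in which $g_{j-1}B$ and $g_jB$ have relative position $s_{\alpha_j}$. The group $\exp(\mathbb C\xi)$ fixes both ends, so it fixes every term. Since $\xi$ is nilpotent, it lies in every $g_j\fn$. Thus $\xi\in g_{j-1}\fn\cap g_j\fn=g_j\fu_{\alpha_j}$, and the points $(\xi,g_{j-1}B)$ and $(\xi,g_jB)$ lie on one $\alpha_j$-line.
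\end{proof}

\begin{Lem}\label{step}
Let $z\in W$ and $\alpha\in\Delta$. An $\alpha$-line which meets $\Ch(\cL_z)$ is contained in $\Ch(\cL_{z'})$ for some $z'\le_Rz$.
\end{Lem}

\begin{proof}
Put $s=s_\alpha$, $D=D_\alpha$ and $q=q_\alpha$, and let $\pi:\cB\to G/P_\alpha$ be the projection. We have $T_x\subset D$ if and only if $\fn\cap x^{-1}\fn\subset\fu_\alpha$, that is, if and only if $xs<x$. In that case $T_x=q^{-1}(S_x)$, where $S_x$ is the closure of the conormal bundle of $\pi(C_x)$. The varieties $S_x$ with $xs<x$ are distinct, have dimension $d-1$, and are the irreducible components of $q(D\cap\mu^{-1}(\fn))$.

Let $F$ be an $\alpha$-line meeting $T_x$, where $m_{x,z}\ne0$. If $xs<x$, then $F\subset T_x$ and we take $z'=z$. So assume $xs>x$. Then $zs>z$ by Lemma \ref{cc}(3), and $T_x\cap D$ has pure dimension $d-1$. Choose a component $R$ of $T_x\cap D$ which meets $F$.

If $\dim q(R)<d-1$, then $q^{-1}(q(R))$ is irreducible of dimension at most $d-1$, so it equals $R$. Hence $F\subset R\subset T_x$, and again $z'=z$ will do. Otherwise $q(R)=S_y$ for some $y$ with $ys<y$, and $F\subset T_y$. If $m_{y,z}\neq0$, we are done. It remains to treat the case $m_{y,z}=0$.

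Since $zs>z$, the direct image $\pi_+\cL_z$ is concentrated in degree zero. Its pullback to $\cB$ is a direct sum of modules $\cL_{z'}$ with $z'\le_Rz$. This is the geometric form of the rule \cite[\S2.3]{KL} for multiplying a Kazhdan--Lusztig basis element on the right by that of $s$. The formula for the characteristic cycle of a proper direct image \cite[Proposition 9.4.2]{KS} gives
\begin{equation}\label{push}
\CC(\pi_+\cL_z)=\sum_{x'\in W}m_{x',z}\,q_*\big(D\cdot[T_{x'}]\big),
\end{equation}
where $D\cdot[T_{x'}]$ is the intersection class supported on $D\cap T_{x'}$.

Consider the coefficient of $[S_y]$ in \eqref{push}. A term with $x's<x'$ is a multiple of $[S_{x'}]$. It contributes nothing, because $m_{y,z}=0$. For $x's>x'$ the intersection is proper, so the term is an effective cycle. The term $x'=x$ contributes a positive number, because $R\to S_y$ is generically finite. Therefore $S_y\subset\Ch(\pi_+\cL_z)$. Pulling back along the smooth map $\pi$, we obtain $T_y\subset\Ch(\cL_{z'})$ for some $z'\le_Rz$.
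\end{proof}

\begin{proof}[Proof of Theorem \ref{sat}]
Let $\Sigma$ be the union on the left. By Lemma \ref{cc}(2) and (4), we have $\mu(\Sigma)=V(L_w)$. By Lemma \ref{step}, $\Sigma$ contains every $\alpha$-line that it meets. By Lemma \ref{lines}, it is a union of fibers of $\mu$. This proves the equality. Finally, $\cV(x)\subset V(L_w)$ means that $T_x\subset\mu^{-1}(V(L_w))=\Sigma$. This holds exactly when $T_x$ is one of the components of $\Sigma$.
\end{proof}

\section{Integral highest weight modules}

In this section we prove Tanisaki's conjecture and derive its consequences.

\begin{definition}
A nilpotent orbit $\cO$ is \emph{triangular} if its orbital varieties can be numbered $Y_1,\dots,Y_N$ so that, for suitable $w_1,\dots,w_N\in W$,
\begin{equation}\label{tri}
\cV(w_i)\subset Y_i\subset V(L_{w_i})\subset Y_1\cup\dots\cup Y_i\qquad(1\le i\le N).
\end{equation}
\end{definition}

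If \eqref{tri} holds, then $\cO_{w_i}=\cO$ for all $i$, and the varieties $V(L_{w_i})$ are distinct. By Lemmas \ref{cc}(4) and \ref{count}, the $w_i$ then represent the right cells in the two-sided cell of $\cO$, each exactly once. Theorem \ref{A} is thus the following statement.

\begin{Thm}\label{main}
Every special nilpotent orbit is triangular.
\end{Thm}

\subsection{The smallest orbit at an integral infinitesimal character}

Let $K\subset\Delta$. The simple highest weight modules whose integral infinitesimal character has singular simple roots $K$ are indexed by $W^K$. As in the study of $\nu$-minimal modules in \cite[\S5]{BMXX}, one has
\begin{equation}\label{low}
w_0w_K\le_Lz\qquad\text{for all }z\in W^K.
\end{equation}
Indeed, write $w_0=xzw_K$. The lengths of the three factors add up to $\ell(w_0)$, so Lemma \ref{cells}(1) applies to $w_0w_K=xz$.

\begin{Pro}\label{base}
For every $K\subset\Delta$, the orbit $\cO_{w_0w_K}$ is triangular.
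\end{Pro}

\begin{proof}
Let $\sC$ be the two-sided cell of $w_0w_K$. The left cell of $w_0w_K$ lies in $W^K$ by Lemma \ref{cells}(2). Hence every right cell in $\sC$ meets $W^K$, by Lemma \ref{cells}(4). In each right cell $\Gamma_i\subset\sC$, choose an element $w_i$ of maximal length in $\Gamma_i\cap W^K$. Number the cells so that
\[
\ell(w_1)\le\ell(w_2)\le\dots\le\ell(w_N).
\]
We claim that
\begin{equation}\label{sep}
\cV(w_i)\not\subset V(L_{w_j})\qquad\text{whenever }j<i.
\end{equation}

Suppose not. Theorem \ref{sat} gives $z\le_Rw_j$ with $m_{w_i,z}\ne0$. Since $w_i\in W^K$, Lemma \ref{cc}(3) shows that $z\in W^K$. By \eqref{low}, we have $w_0w_K\le_Lz\le_Rw_j$, and both ends of this chain lie in $\sC$. Thus $z\in\sC$, and then $z\in\Gamma_j$ by Lemma \ref{cells}(3). The choice of $w_j$ gives $\ell(z)\le\ell(w_j)\le\ell(w_i)$. On the other hand, $w_i\le z$ by Lemma \ref{cc}(1). So $w_i=z\in\Gamma_j$, which is absurd. This proves \eqref{sep}.

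By Lemma \ref{cc}(1) and (2), some component $Y_i$ of $V(L_{w_i})$ contains $\cV(w_i)$. It is an orbital variety of $\cO_{w_0w_K}$. By \eqref{sep}, it is not a component of $V(L_{w_j})$ for any $j<i$. In particular, $Y_1,\dots,Y_N$ are distinct. By Lemma \ref{count}, they are all the orbital varieties of the orbit. Every component of $V(L_{w_j})$ is therefore some $Y_i$, and necessarily $i\le j$.
\end{proof}

\begin{example}
Let $\Phi$ be of type $D$ or $E$, and let $K$ consist of the branch node. Then $\cO_{w_0w_K}$ is the minimal orbit. The elements chosen above are $v_\alpha w_0$ for $\alpha\in\Delta$, where $v_\alpha$ is the product of the simple reflections along the path from $\alpha$ to the branch node. By \cite[Theorem 4.2]{BMXX}, the associated variety of $L_{v_\alpha w_0}$ is the closure of the $B$-orbit of a root vector for $\alpha$. So no lower terms occur in \eqref{tri} in this case.
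\end{example}

\subsection{Induced orbits}

Fix $I\subset\Delta$. Every element of $W$ is uniquely a product $yv$ with $y\in W^I$ and $v\in W_I$. For $y\in W^I$, we have $y^{-1}\fn\cap\fl_I=\fn_I$ and $B_I\subset y^{-1}By$. Given a closed irreducible $B_I$-stable subset $Z\subset\fn_I$, define
\[
y*Z=\overline{B\,y\big(Z+(\fu_I\cap y^{-1}\fn)\big)}.
\]
This is a closed irreducible subset of $\fn$, and the operation preserves inclusions. Note that $1*Z=Z+\fu_I$.

\begin{Lem}\label{indlem}
Let $y,y'\in W^I$ and $v,v'\in W_I$.
\begin{enumerate}
\item $\cV(yv)=y*\cV^I(v)$.
\item $m_{yv',yv}=m^I_{v',v}$.
\item If $m_{y'v',yv}\ne0$, then $y'\le y$ and $\cV^I(v')\subset\overline{\cO^I_v}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Since $v\fn=v\fn_I\oplus\fu_I$, we have
\[
y^{-1}(\fn\cap yv\fn)=(\fn_I\cap v\fn_I)\oplus(\fu_I\cap y^{-1}\fn).
\]
The group $B_I$ preserves the second summand, and $ByB_I=By$. Now apply $By$ to both sides and take closures.

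(2) Let $E\subset\cB$ be the preimage of the cell $ByP_I/P_I$. Let $U_y$ be the unipotent subgroup with Lie algebra $\fn\cap y\bar\fn$. The map $(a,p)\mapsto ayp$ is an isomorphism $U_y\times P_I/B\to E$, and it takes $U_y\times C^I_{v'}$ onto $C_{yv'}$. On the open set $\cB\setminus(\overline E\setminus E)$, the module $\cL_{yv}$ is the direct image, from the smooth closed subvariety $E$, of the pullback of $\cL^I_v$ along $E\to P_I/B$. Smooth pullbacks and closed embeddings preserve the multiplicities of conormal varieties. This gives (2).

(3) The projection $W\to W^I$ preserves the Bruhat order, so $y'\le y$. Put $x=y'v'$ and $w=yv$. Then $m_{x^{-1},w^{-1}}\ne0$, and $w^{-1}\le_Rv^{-1}$ by Lemma \ref{cells}(1). Lemma \ref{cc} gives
\[
\fn\cap x^{-1}\fn\subset V(L_{w^{-1}})\subset V(L_{v^{-1}}).
\]
All elements below $v^{-1}$ in the Bruhat order lie in $W_I$. Hence (1) and (2), with $y=1$, show that
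\[
V(L_{v^{-1}})=V(L^I_{v^{-1}})+\fu_I\subset\overline{\cO^I_v}+\fu_I.
\]
Here we used $\cO^I_{v^{-1}}=\cO^I_v$. Intersecting with $\fl_I$, we get $\fn_I\cap v'^{-1}\fn_I\subset\overline{\cO^I_v}$. The right side is closed and stable under $v'$ and $B_I$, so it contains $\cV^I(v')$.
\end{proof}

\begin{Pro}\label{indpro}
If $\cO'$ is a triangular orbit of $\fl_I$, then $\cO=\Ind_{\fl_I}^{\fg}\cO'$ is triangular.
\end{Pro}

\begin{proof}
Let $Z_1,\dots,Z_r$ and $v_1,\dots,v_r$ satisfy \eqref{tri} for $\cO'$. By \eqref{ind}, each $y*Z_j$ lies in $\overline\cO\cap\fn$.

We first show that every orbital variety of $\cO$ has the form $y*Z_j$. Let $\xi\in\cO\cap\fn$. By \eqref{ind} and \eqref{bdry}, it is conjugate to an element of the $P_I$-stable set $\cO'+\fu_I$. The Bruhat decomposition gives $\xi=by\eta$ with $b\in B$, $y\in W^I$ and
\[
\eta\in(\cO'+\fu_I)\cap y^{-1}\fn=(\cO'\cap\fn_I)+(\fu_I\cap y^{-1}\fn).
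\]
So the finitely many sets $y*Z_j$ cover $\cO\cap\fn$. An orbital variety of $\cO$ is therefore contained in one of them. Being a component of $\overline\cO\cap\fn$, it equals that set.

Choose a total order on $W^I$ refining the Bruhat order, and order the pairs $(y,j)$ lexicographically. The \emph{label} of an orbital variety $Y$ of $\cO$ is the smallest pair $(y,j)$ with $Y=y*Z_j$. Number these varieties $Y_1,\dots,Y_N$ by increasing label. If $Y_i$ has label $(y,j)$, put $w_i=yv_j$. We verify \eqref{tri}.

By Lemma \ref{indlem}(1), we have $\cV(w_i)=y*\cV^I(v_j)\subset y*Z_j=Y_i$, and also
\begin{equation}\label{union}
V(L_{w_i})=\bigcup_{m_{y'v',\,yv_j}\ne0}y'*\cV^I(v').
\end{equation}
Since $Z_j$ is a component of $V(L^I_{v_j})$, it equals $\cV^I(v')$ for some $v'$ with $m^I_{v',v_j}\ne0$. By Lemma \ref{indlem}(2), $Y_i$ is thus a term of \eqref{union}. By Lemma \ref{indlem}(3), every term has $\cV^I(v')\subset\overline{\cO'}$, and hence lies in $\overline\cO$. So $Y_i\subset V(L_{w_i})\subset\overline\cO$, which forces $\cO_{w_i}=\cO$.

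Let $Y$ be any component of $V(L_{w_i})$. It is an orbital variety of $\cO$, and it equals some term $y'*\cV^I(v')$ of \eqref{union}. Since $Y$ meets $\cO$, \eqref{bdry} shows that $\cV^I(v')$ meets $\cO'$. We have $\cV^I(v')\subset Z_k$ for some $k$, and then $Y=y'*Z_k$ by maximality. Lemma \ref{indlem}(3) gives $y'\le y$. If $y'=y$, then Lemma \ref{indlem}(2) gives
\[
\cV^I(v')\subset V(L^I_{v_j})\subset Z_1\cup\dots\cup Z_j,
\]
and we may take $k\le j$. In either case $(y',k)\le(y,j)$. The label of $Y$ is thus at most that of $Y_i$, and $Y\in\{Y_1,\dots,Y_i\}$.
\end{proof}

\subsection{Special orbits}

Let $\fg^\vee$ be the Langlands dual Lie algebra, with adjoint group $G^\vee$. We identify its Weyl group with $W$, and write $\check\cO_w$ for the special orbit of $\fg^\vee$ attached to $w$. The duality map $d_{\fg}$ of Spaltenstein and Barbasch--Vogan takes nilpotent orbits of $\fg^\vee$ to special orbits of $\fg$. It satisfies
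\begin{equation}\label{dual}
d_\fg(\check\cO_w)=\cO_{w_0w},\qquad d_\fg(G^\vee\cO'')=\Ind_{\fl_I}^{\fg}d_{\fl_I}(\cO'')
\end{equation}
for all $w\in W$ and all nilpotent orbits $\cO''$ of $\fl_I^\vee$. See \cite[\S3 and Proposition A2]{BV85}, and also \cite[Chapter III]{Sp} and \cite[Theorem 8.3.1]{CM}.

\begin{Lem}\label{BC}
Every special orbit has the form $\Ind_{\fl_I}^{\fg}\cO^I_{w_Iw_K}$ for some $K\subset I\subset\Delta$.
\end{Lem}

\begin{proof}
Write the orbit as $\cO_{w_0w}$. By the Bala--Carter theorem \cite[\S8.2]{CM}, we have $\check\cO_w=G^\vee\cO''$, where $\cO''$ is the Richardson orbit of a parabolic subalgebra of a Levi subalgebra. After conjugation, the Levi subalgebra is $\fl_I^\vee$ and the parabolic is the standard one of type $K\subset I$. The Schubert variety of $w_K$ is smooth, so the simple module indexed by $w_K$ has the nilradical of this parabolic as its associated variety. Hence $\cO''=\check\cO^I_{w_K}$. Applying \eqref{dual} to $\fg$ and to $\fl_I$, we obtain
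\[
\cO_{w_0w}=d_\fg(G^\vee\check\cO^I_{w_K})=\Ind_{\fl_I}^{\fg}\cO^I_{w_Iw_K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write the orbit as in Lemma \ref{BC}. Proposition \ref{base}, applied to $[\fl_I,\fl_I]$, shows that $\cO^I_{w_Iw_K}$ is triangular. Now apply Proposition \ref{indpro}.
\end{proof}

\subsection{Right cells and associated varieties}

\begin{Thm}\label{cons}
Let $\fg$ be semisimple.
\begin{enumerate}
\item There is exactly one bijection $w\mapsto Y_w$, from right cells to orbital varieties of special orbits, such that $Y_w$ is a component of $V(L_w)$. Moreover, $Y_w\subset\fu_I$ if and only if $s_\alpha w<w$ for all $\alpha\in I$.
\item For integral $\lambda$ and $\nu$, one has $V(L(\lambda))=V(L(\nu))$ if and only if $w_\lambda\sim_Rw_\nu$.
\item Every special orbit has an orbital variety of the form $V(L_w)$.
\end{enumerate}
\end{Thm}

\begin{proof}
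Fix data \eqref{tri} for each special orbit.

(1) Put $Y_w=Y_i$ for $w\sim_Rw_i$. Any other such bijection sends the cell of $w_i$ to $Y_{\sigma(i)}$, for a permutation $\sigma$ with $\sigma(i)\le i$ for all $i$. Hence $\sigma$ is the identity. For the last assertion we may assume $w=w_i$, by Lemma \ref{cells}(2). If $Y_w\subset\fu_I$, then $\fn\cap w\fn\subset\fu_I$, so $s_\alpha w<w$ for $\alpha\in I$. Conversely, these inequalities imply $V(L_w)\subset\fu_I$ by \cite[Proposition 4.1]{BMXX}.

(2) By Lemma \ref{AV}, it suffices to consider the modules $L_w$. The variety $V(L_w)$ is constant on right cells and determines $\cO_w$. The right cell of $w$ is then that of $w_i$, where $i$ is the largest index with $Y_i\subset V(L_w)$.

(3) By \eqref{tri}, we have $Y_1=V(L_{w_1})$.
\end{proof}

\begin{Rem}
One has $\Ann(L_w)=\Ann(L_z)$ exactly when $w\sim_Lz$. So $\Ann(L_w)\mapsto Y_{w^{-1}}$ is a canonical bijection from the primitive ideals of infinitesimal character $\rho$ to the orbital varieties of special orbits.
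\end{Rem}

\section{Nonintegral highest weight modules}

In this section we prove the following result on weak quantization in type $A$.

\begin{Thm}\label{typeA}
Let $\fg=\mathfrak{sl}_n$.
\begin{enumerate}
\item For every $\lambda\in\fh^*$, the variety $V(L(\lambda))$ is a union of varieties $V(L_z)$ with $z\in W$.
\item The orbital variety $\cV(w)$ is weakly quantizable if and only if $V(L_w)$ is irreducible.
\end{enumerate}
\end{Thm}

\begin{example}\label{will}
Williamson \cite{Wi} proved that $m_{x,y}\ne0$ for the following elements of $S_{12}$, written in one-line notation:
\[
x=(4,3,8,7,2,1,10,9,6,5,12,11),\quad y=(4,3,8,7,10,2,12,6,9,1,11,5).
\]
They lie in one right cell and in different left cells. Put $v_*=y^{-1}$. Then $\cV(x^{-1})$ and $\cV(v_*)$ are distinct components of $V(L_{v_*})$. By Theorem \ref{typeA}, $\cV(v_*)$ is not weakly quantizable. A fortiori it has no strong quantization in the sense of \cite[1.3]{JM}. This variety has dimension $52$ and belongs to the orbit of Jordan type $(4,4,2,2)$. Its standard tableau has rows $(1,3,5,7)$, $(2,4,9,11)$, $(6,8)$ and $(10,12)$.
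\end{example}

The proof uses Joseph's characteristic polynomials $p_Y\in S(\fh^*)$, one for each orbital variety $Y$. For the following properties, see \cite{Jo84,Ho84,BBM}.

\begin{Lem}\label{poly}
Let $M$ be a nonzero highest weight module.
\begin{enumerate}
\item The expression $\ch M\cdot\prod_{\alpha\in\Phi^+}(1-e^{-\alpha})$ is a finite sum of exponentials. The lowest nonzero homogeneous term of its Taylor series on $\fh$ is $\sum_Yc_Yp_Y$. Here $Y$ runs over the components of $V(M)$ of maximal dimension, and $c_Y>0$ is the multiplicity of $\gr M$ along $Y$.
\item The polynomials $p_Y$ of a given orbit form a basis of its Springer representation. In particular, the polynomials of all the orbital varieties of $\fg$ are linearly independent.
\end{enumerate}
\end{Lem}

The next proposition holds in every type. The deformation in its proof is of the kind introduced by Jantzen \cite{Ja}.

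\begin{Pro}\label{deform}
For every $\lambda\in\fh^*$, the variety $V(L(\lambda))$ is a union of varieties $V(L(\nu))$ for which $\Phi_{[\nu]}$ has the same rank as $\Phi$.
\end{Pro}

\begin{proof}
Let $\fh'\subset\fh$ be the span of the coroots of $\Phi_{[\lambda]}$. Choose coroots $\beta_1^\vee,\dots,\beta_k^\vee$ whose images form a basis of $\fh/\fh'$. Define $\eta\in\fh^*$ by
\[
\eta|_{\fh'}=0,\qquad\langle\lambda+\eta,\beta_j^\vee\rangle=0\quad(1\le j\le k).
\]
Then $\Phi_{[\lambda+\eta]}$ has full rank.

For $t\in\mathbb C$ outside a countable set, we have $\Phi_{[\lambda+t\eta]}=\Phi_{[\lambda]}$. The weights $\lambda+t\eta$ and $\lambda$ agree on the coroots of this system, and its Weyl group fixes $\eta$. The coefficients of a simple character in terms of Verma characters depend only on the integral Weyl group with its simple reflections, the stabilizer of the anti-dominant weight, and the coset indexing the module \cite[Theorem 11]{So}. Hence, for these $t$,
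\begin{equation}\label{generic}
\ch L(\lambda+t\eta)=e^{t\eta}\ch L(\lambda).
\end{equation}

Now regard $t$ as an indeterminate. Take the Verma module over $\mathbb C[t]$ of highest weight $\lambda+t\eta-\rho$, and divide it by the radical of its contravariant form. Each weight space of the quotient is finitely generated and torsion free over $\mathbb C[t]$, hence free. Its rank is the generic rank of the form on that weight space. By \eqref{generic}, this is the corresponding weight multiplicity of $L(\lambda)$. Specializing at $t=1$, we obtain a highest weight module $M$ with
\[
\ch M=e^{\eta}\ch L(\lambda).
\]

Multiplication by $e^\eta$ does not change the lowest term of a Taylor series. By Lemma \ref{poly}, $V(M)$ and $V(L(\lambda))$ have the same components of maximal dimension. The associated varieties of simple modules are equidimensional, by Lemmas \ref{SS} and \ref{AV}. So $V(L(\lambda))$ is the union of the $V(L(\nu))$, taken over the composition factors $L(\nu)$ of $M$ with $\dim V(L(\nu))=\dim V(M)$. Each such $\nu$ lies in $\lambda+\eta+\mathbb Z\Phi$, and therefore $\Phi_{[\nu]}=\Phi_{[\lambda+\eta]}$.
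\end{proof}

\begin{proof}[Proof of Theorem \ref{typeA}]
For $\mathfrak{sl}_n$, the system $\Phi_{[\nu]}$ consists of the roots $\varepsilon_i-\varepsilon_j$ with $\nu_i-\nu_j\in\mathbb Z$. It has rank $n-1$ only when $\nu$ is integral. So (1) follows from Proposition \ref{deform} and Lemma \ref{AV}.

In type $A$ every orbit is special, and $w\mapsto\cV(w)$ induces a bijection from right cells to orbital varieties \cite[II.9.8]{Sp}. By \eqref{tri}, we have $\cV(w)\subset Y_w$. Summing dimensions over all right cells gives $Y_w=\cV(w)$.

If $V(L_w)$ is irreducible, it equals $Y_w$, which is therefore weakly quantizable. Conversely, suppose that $Y_w=V(L(\lambda))$. As $Y_w$ is irreducible, (1) gives $Y_w=V(L_z)$ for some $z\in W$. Then $Y_z=Y_w$, so $z\sim_Rw$. Thus $V(L_w)=V(L_z)$ is irreducible.
\end{proof}

\section{Classical Lie algebras of large rank}

In this section we show that the behavior in Example \ref{will} is typical.

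\begin{Thm}\label{asym}
There is $\varepsilon>0$ such that the following holds for $\Phi=A_n$, $B_n$, $C_n$ or $D_n$, provided that $n$ is large enough.
\begin{enumerate}
\item $V(L_w)$ has at least $e^{\varepsilon n}$ irreducible components for all but at most $e^{-\varepsilon n}|W|$ elements $w\in W$.
\item The proportion of orbital varieties of $\fg$ which are weakly quantizable is at most $e^{-\varepsilon n}$.
\end{enumerate}
\end{Thm}

For $I\subset\Delta$, let $\pr_I:\fn\to\fn_I$ be the projection along $\fu_I$. Let $L^I(\lambda)$ be the $\fl_I$-submodule of $L(\lambda)$ generated by a highest weight vector. It is a simple $\fl_I$-module. The following compatibility is elementary; for orbital varieties of $\mathfrak{sl}_n$ it appears in \cite[2.14]{JM}.

\begin{Lem}\label{res}
Let $I\subset\Delta$.
\begin{enumerate}
\item For every $\lambda\in\fh^*$, one has $\pr_I V(L(\lambda))=V(L^I(\lambda))$.
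\item If $w=vy^{-1}$ with $v\in W_I$ and $y\in W^I$, then $\pr_IV(L_w)=V(L^I_v)$ and $\pr_I\cV(w)=\cV^I(v)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Grade $\fg$ by giving the simple roots in $I$ degree $0$ and the other simple roots degree $1$. The corresponding one-parameter subgroup contracts $\fn$ onto $\fn_I$. Hence $\pr_IX=X\cap\fn_I$ for every closed $B$-stable subset $X\subset\fn$. In particular, $\pr_IX$ is closed.

(1) Let $J\subset U(\bar\fn)$ be the annihilator of a highest weight vector. Then $V(L(\lambda))$ is the zero set of $\gr J\subset S(\bar\fn)=\mathbb C[\fn]$. Both $J$ and $\gr J$ are homogeneous for the above grading. Homogeneous functions of nonzero degree vanish on $\fn_I$. The degree zero part of $\gr J$ is $\gr(J\cap U(\bar\fn_I))$, whose zero set in $\fn_I$ is $V(L^I(\lambda))$. This proves (1).

(2) We have $-w\rho=v(-y^{-1}\rho)$, and $-y^{-1}\rho$ is regular, integral and anti-dominant for $\fl_I$. So the first equality follows from (1) and Lemma \ref{AV}. For the second, note that $w\fn\cap\fl_I=v\fn_I$. Hence $\pr_I(B(\fn\cap w\fn))=B_I(\fn_I\cap v\fn_I)$, and we take closures.
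\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Put $k=\lfloor n/12\rfloor$ and $\delta=1/12!$. Choose $I=I_1\sqcup\dots\sqcup I_k\subset\Delta$ of type $A_{11}\times\dots\times A_{11}$, so that $W_I=S_{12}^k$. For $w\in W$, write $w=vy^{-1}$ with $y\in W^I$ and $v=(v_1,\dots,v_k)\in W_I$. Let $b(w)$ be the number of indices $j$ for which $v_j$ is the element $v_*$ of Example \ref{will}. All fibers of the map $w\mapsto v$ have the same size. So for uniformly distributed $w$, the number $b(w)$ has the binomial distribution with parameters $k$ and $\delta$.

(1) By Lemma \ref{res}, $V(L_w)$ maps onto $V(L^I_v)=\prod_jV(L^{I_j}_{v_j})$. This product has at least $2^{b(w)}$ components, and therefore so does $V(L_w)$. By Hoeffding's inequality, the proportion of $w$ with $b(w)\le\delta k/2$ is at most $e^{-\delta^2k/2}$. This proves (1).

(2) Suppose that $\cV(w)=V(L(\lambda))$. Apply Lemma \ref{res} and project to the $j$-th factor. This shows that $\cV^{I_j}(v_j)$ is a weakly quantizable orbital variety of $\mathfrak{sl}_{12}$, so $v_j\ne v_*$. Thus $\cV(w)$ is weakly quantizable for at most $(1-\delta)^k|W|$ elements $w$.

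Let $N_\cO$ be the number of orbital varieties of $\cO$, and $Q_\cO$ the number of weakly quantizable ones. Let $r$ be the number of nilpotent orbits, and put $a=\max_\cO|A(\cO)|$. Lemma \ref{SS} gives
\[
\sum_\cO Q_\cO N_\cO\le(1-\delta)^k|W|,\qquad|W|\le a\sum_\cO N_\cO^2.
\]
Since $Q_\cO\le N_\cO$, the Cauchy--Schwarz inequality yields
\[
\Big(\sum_\cO Q_\cO\Big)^2\le r\sum_\cO Q_\cO N_\cO\le ra(1-\delta)^k\Big(\sum_\cO N_\cO\Big)^2.
\]
Nilpotent orbits are described by partitions of a fixed integer $m\le2n+1$, and each partition gives at most two orbits. If the partition has $h$ distinct parts, then $|A(\cO)|\le2^h$ and $h\le\sqrt{2m}$; see \cite[\S5.1, \S6.1]{CM}. The number of partitions of $m$ is $e^{O(\sqrt m)}$, so $ra=e^{O(\sqrt n)}$. The factor $(1-\delta)^k$ decays exponentially in $n$, and (2) follows.
\end{proof}

\begin{Rem}
Theorem \ref{main} identifies the leading component of $V(L_w)$, but it does not say which of the earlier varieties occur. Our arguments also leave open whether every nonspecial orbit has a weakly quantizable orbital variety, as was hoped in \cite{Jo98}. By Proposition \ref{deform}, only weights whose integral root system has full rank are relevant to that question.
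\end{Rem}

\end{document}
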